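# A simply connected variety with a non-trivial stratified bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault and Mehta proved Gieseker's conjecture that a simply connected smooth projective variety in characteristic $p$ has only trivial stratified bundles. Esnault asked whether the same holds for quasi-projective varieties. We show that it does not, over every algebraically closed field of positive characteristic and already in rank two. We also determine exactly which normal varieties satisfy the Künneth formula for the étale fundamental group.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Varieties are integral, $F$ is the absolute Frobenius, and $\pi_1$ is the full étale fundamental group.

A *stratified bundle* on a smooth variety $Y$ is an $\mathcal O_Y$-coherent $\mathcal D_{Y/k}$-module. By a theorem of Katz [Gi, Thm. 1.3], it is the same as a sequence of vector bundles $E_n$ with isomorphisms $F^*E_{n+1}\simeq E_n$. These objects play the role of complex local systems.

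A central problem is to understand how far coverings govern stratified bundles. Lavanda [La], for example, obtains stratified bundles on a curve from the pro-étale coverings of its semistable reduction. The basic test is the following analogue of the theorem of Malcev and Grothendieck.

**Question** (Esnault [Es, Questions 3.2(ii)]; Esnault–Srinivas [ES, Question i)]). *Let $Y$ be a smooth quasi-projective variety over $k$ with $\pi_1(Y)=1$. Is every stratified bundle on $Y$ trivial?*

No regularity at infinity is imposed, because $\pi_1$ also sees wildly ramified coverings. All previously known results point to a positive answer.

- For projective $Y$ this is Gieseker's conjecture [Gi], proved by Esnault and Mehta [EM].
- Esnault and Srinivas [ES] proved it for the regular locus of a normal projective variety over $\overline{\mathbb F}_p$.
- Kindler [Ki] proved it for arbitrary smooth $Y$ in rank one.
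- Langer and Zhang [LZ] extended [EM] to normal proper varieties. Relative versions for projective varieties are due to Sun and Zhang [SZ] and to Langer [Lg], among others.

We show that the answer is no.

**Theorem A.** *Over every algebraically closed field $k$ of characteristic $p>0$ there is a smooth quasi-projective variety $Y$ of dimension $12$ such that*

1. *$\pi_1(Y)=1$ and $\mathcal O(Y)=k$;*
2. *$H^1(Y,\mathcal O_Y)$ contains an infinite-dimensional subspace on which $F$ is bijective.*

*Consequently $Y$ carries a stratified bundle of rank two that is not trivial, even as a vector bundle. The group $\operatorname{Ext}^1(\mathcal O_Y,\mathcal O_Y)$ in the category of stratified bundles is infinite-dimensional.*

The consequence is immediate. Take $y_0\ne0$ in the subspace, and classes $y_n$ with $Fy_{n+1}=y_n$. Let $E_n$ be the extension of $\mathcal O_Y$ by $\mathcal O_Y$ with class $y_n$. Then $F^*E_{n+1}\simeq E_n$ as extensions, so $y_0$ lifts to an extension of stratified bundles. Finally $E_0$ is not trivial, because $h^0(E_0)=1$.

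Rank two is the smallest possible, by Kindler's theorem. Products with projective spaces give examples in all dimensions $\ge12$. The morphism $Y\to\operatorname{Spec}k$ also answers the relative question [Es, Questions 3.2(i)] negatively. We make no claim about the separate question for regular singular bundles and the tame fundamental group [Es, Questions 3.1].

To control the non-abelian coverings of $Y$ we prove a Künneth formula. Grothendieck proved this formula when one factor is proper [SGA1, X 1.7], and Cheng [Ch] proved it for tame fundamental groups. For $\pi_1$ it fails on $\mathbb A^1\times\mathbb A^1$. We show that global functions are the only obstruction.

**Theorem B.** *Let $W$ be a normal variety over $k$. Then $\mathcal O(W)=k$ if and only if*
$$\pi_1(W\times T)\to\pi_1(W)\times\pi_1(T)$$
*is an isomorphism for every smooth quasi-projective variety $T$.*

**The idea.** A finite-dimensional space with bijective Frobenius is spanned by fixed vectors, and fixed vectors in $H^1(\mathcal O)$ are Artin–Schreier coverings. In infinite dimension there need not be fixed vectors: Frobenius may act on a module over a ring $A$ through a non-constant unit of $A$.

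We realize this in the cohomology of a fibration $X\to B$ over a complete curve, whose fibres are additive groups $\mathbb G_a^5$ with an action of $A$. A quotient of $X$ by a finite group gives a smooth variety $W$ with only constant functions and with $\pi_1(W)^{\rm ab}$ finite. By Theorem B, the Hilbert square of $W$ has finite fundamental group. Its universal cover is $Y$.

The construction uses ideas from Anderson's $t$-motives [An], Drinfeld's shtukas [Dr], and the cohomology of $\tau$-sheaves of Böckle and Pink [BP]. Our complete family is modelled on the $\mathcal D$-elliptic sheaves of Laumon, Rapoport and Stuhler [LRS]. Everything we need about it is proved below from an explicit matrix. The use of a symmetric square to abelianize $\pi_1$ is classical.

## 2. The Künneth formula

We use the following remark several times. If $W$ is normal with $\mathcal O(W)=k$, and $W'\to W$ is a finite surjective morphism of varieties, then $\mathcal O(W')=k$. Indeed, the minimal polynomial over $k(W)$ of a regular function on $W'$ has coefficients in $\mathcal O(W)$.

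*Proof of Theorem B.* Suppose $u\in\mathcal O(W)$ is non-constant, and let $w\in W(k)$. The covering $y^p-y=(u-u(w))z$ of $W\times\mathbb A^1_z$ is non-trivial, but it is trivial on $W\times\{0\}$ and on $\{w\}\times\mathbb A^1$. So the formula fails. From now on assume $\mathcal O(W)=k$.

*Step 1: $T$ is an affine curve.* The map is surjective because both projections have sections. For injectivity, it suffices to show that each connected finite étale covering $Z\to W\times T$ is dominated by a product of finite étale coverings.

Fix $c\in T(k)$. Replace $W$ by a connected finite étale covering, and $Z$ by a component of its pullback, so that $Z$ splits over $W\times\{c\}$. Let $y:W\to Z$ be one of the sections over $c$. Choose an affine neighbourhood $T_0$ of $c$ and an étale function $z:T_0\to\mathbb A^1$ vanishing only at $c$. Put $K=k(W)$. Expansion along $y$ gives an embedding $k(Z)\subset K((z))$.

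The curve $Z_K$ is connected and has a rational point, so it is geometrically connected. Let $y_\infty$ be a point at infinity of the smooth completion of $Z_{\bar K}$. The $\bar K$-points of the Jacobian form a $p$-divisible group, so there is a rational function $g$ with
$$\operatorname{div}(g)\equiv y-y_\infty \pmod p .$$
It is defined over a finite extension $K'$ of $K$. Let $W'$ be the normalization of $W$ in $K'$, and let $Z'$ be the pullback of $Z$ to $W'\times T_0$. This is a normal variety, smooth over $W'$. We claim that
$$h=\frac zg\,\frac{\partial g}{\partial z}$$
is regular on $Z'$.

It suffices to check this in codimension one. On the generic fibre of $Z'\to W'$, the only pole of $dg/g$ is a simple pole at $y$, with residue $1$. Every other point of codimension one lies over a point of codimension one of $W'$, with uniformizer $\varpi$. By smoothness, $g$ is locally a power of $\varpi$ times a unit. Since $\partial\varpi/\partial z=0$, the claim follows.

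The coefficients of the expansion of $h$ along $y$ are therefore regular functions on $W'$, hence constants. So $h\in k[[z]]$.

The function $h$ has value $1$ at $y$ and value $0$ at the other points over $c$. Its characteristic polynomial over $\bar K(T)$ thus specializes at $c$ to a polynomial with a simple root, and is not a proper power. Hence $\bar K(Z_{\bar K})=\bar K(T)(h)$.

Since $k((z))$ and $\bar K$ are linearly disjoint over $k$, the field $L=k(T)(h)$ is finite over $k(T)$. The subfields $k(Z)$ and $KL$ of $K((z))$ have the same compositum with $\bar K$. They are equal, because $K((z))$ and $\bar K$ are linearly disjoint over $K$. By normality, $Z=W\times T'$, where $T'$ is the normalization of $T$ in $L$. The map $T'\to T$ is étale because $Z\to W\times T$ is.

*Step 2: general $T$.* We may assume $\dim T\geq1$. Fix a base point $(w,t)$ and a finite quotient $\Gamma$ of $\pi_1(W\times T)$. Let $Z$ be the corresponding covering, and let $Z_w$ be a component of its restriction to $\{w\}\times T$.

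There is a smooth affine curve $T_1\subset T$, locally closed and passing through $t$, over which both $Z$ and $Z_w$ stay irreducible. To find it, cut repeatedly by general quadrics through $t$. These quadrics embed $T\setminus\{t\}$, so we can use Bertini's theorem [Jo, Thm. 6.10]: if a morphism from a variety to projective space has image of dimension $\ge2$, the preimage of a general hyperplane is irreducible. By flatness, the fibres over $t$ add no components.

Now $\pi_1(W\times T_1)$ surjects onto $\Gamma$, and $\pi_1(T_1)$ and $\pi_1(T)$ have the same image. By Step 1, the images of $\pi_1(W)$ and $\pi_1(T)$ commute and generate $\Gamma$. Letting $\Gamma$ vary, we obtain a surjection $\pi_1(W)\times\pi_1(T)\to\pi_1(W\times T)$. The natural map is a left inverse to it, so both are isomorphisms. ∎

**Corollary 2.1.** *Let $W$ be smooth and quasi-projective, of positive dimension, with $\mathcal O(W)=k$. Let $W^{[2]}$ be its Hilbert scheme of two points. Then $\mathcal O(W^{[2]})=k$, the group $\pi_1(W^{[2]})$ is a quotient of $\pi_1(W)^{\rm ab}$, and there is an $F$-equivariant linear injection $H^1(W,\mathcal O)\to H^1(W^{[2]},\mathcal O)$.*

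*Proof.* In every characteristic $W^{[2]}$ is a smooth quasi-projective variety, and its universal family $\psi:Z\to W^{[2]}$ is the blow-up of $W\times W$ along the diagonal. Thus $\mathcal O(W^{[2]})=k$, and $\pi_1(Z)=\pi_1(W)\times\pi_1(W)$ by Theorem B.

The double covering $\psi$ has a fibre consisting of one point, so a connected étale covering of $W^{[2]}$ stays connected on $Z$. Hence $\psi_*$ is surjective on fundamental groups. The involution $\iota$ of $Z$ fixes the points of the exceptional divisor, exchanges the two factors of $\pi_1(Z)$, and satisfies $\psi\iota=\psi$. So the two commuting factors have the same image in $\pi_1(W^{[2]})$. This proves the second assertion.

The trace $\psi_*\mathcal O_Z\to\mathcal O$ is $a\mapsto a+\iota^*a$, so it commutes with $F$. Send $x\in H^1(W,\mathcal O)$ to the trace of $\mathrm{pr}_1^*x$. The pullback of this class to $Z$ is
$$\mathrm{pr}_1^*x+\mathrm{pr}_2^*x\in H^1(W\times W,\mathcal O)\subset H^1(Z,\mathcal O),$$
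and this restricts to $x$ on $W\times\{w\}$. ∎

## 3. A family of Frobenius modules over a complete curve

### The matrix

For odd $p$, put $q=p$ and $\theta=-1$. For $p=2$, put $q=4$ and take $\theta\in\mathbb F_4\setminus\mathbb F_2$. Write $q=p^e$. With variables $t$ and $S$, put
$$f(S)=S(S-1),\qquad \delta_0=f(S)(S-\theta),\qquad c(t)=t^{q-3}(t+1),$$
$$\Phi_0=\theta(t-1)(1-S)\begin{pmatrix}0&0\\1&0\end{pmatrix}+(\theta-1)tS\begin{pmatrix}1&-1\\1&-1\end{pmatrix}-f(t)f(S)\begin{pmatrix}0&1\\0&0\end{pmatrix},$$
and $\Phi=c(t)\Phi_0$. Direct calculation gives
$$\operatorname{tr}\Phi_0=0,\qquad \det\Phi_0=-(t-\theta)f(t)\,\delta_0,\qquad \Phi_0\binom S1=-(t-\theta)f(S)\binom t1. \tag{1}$$

Let $\Delta=\{0,1,\theta,\infty\}\subset\mathbb P^1_t$. The zeros of $c(t)$ lie in $\Delta$.

Put $n=q^2-1$, and let $\kappa\subset k$ be a finite field with $q^d$ elements, $d$ even. Let $B$ be the smooth projective curve over $\kappa$ with function field
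$$K=\kappa\big(t^{1/n},(t-1)^{1/n},(t-\theta)^{1/n}\big).$$
It is geometrically connected. The covering $\rho:B\to\mathbb P^1_t$ is Galois with group $G=\mu_n^3$, of order prime to $p$. It has ramification index $n$ over $\Delta$ and is étale elsewhere.

We take $\kappa$ so large that all points over $\Delta$ are rational and that there is a point $b_1\in B(\kappa)$ with $t(b_1)\notin\mathbb P^1(\mathbb F_q)$. We also fix a point $b_0$ over $t=0$.

In §§3–4 products are taken over $\mathbb F_p$, and $\mathbb P^1_S$ is the projective line over $\mathbb F_p$. On a product $B\times T$, let $\sigma$ be the $q$-th power Frobenius of $B$ times the identity of $T$. For affine $T$, we also regard sheaves on $B\times T$ as sheaves on $B$ by direct image, and likewise for $\mathbb P^1_t$.

On $V=K(S)^2$ define
$$\tau_0(x)=\Phi\,\sigma(x).$$
This map commutes with $G$. We first show that it has good reduction over $\Delta$.

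For $b$ over $\Delta$, let $O_b$ be the local ring of $B\times\mathbb P^1_S$ at the generic point of $\{b\}\times\mathbb P^1_S$. Let $\varpi\in K$ be a uniformizer.

**Lemma 3.1.** *There are $O_b$-lattices $\Lambda_b\subset V$, permuted by $G$, such that:*

*(a) $\tau_0(\Lambda_b)$ generates $\Lambda_b$;*

*(b) $\Lambda_b\cap\kappa(t,S)^2\subset\varpi\Lambda_b$;*

*(c) the eigenvalues of $\tau_0^d$ on $\Lambda_{b_0}/\varpi\Lambda_{b_0}$ lie in $\kappa^\times\delta_0^{d/2}$.*

*Proof.* Put $\xi=\binom S1$ and $h=c(t)(t-\theta)f(S)$. By (1) and Cayley–Hamilton,
$$\tau_0\xi=-h\binom t1,\qquad \Phi\binom t1=\frac{\det\Phi}{h}\,\xi .$$
Expressing $\binom{t^q}1$ in terms of $\binom t1$ and $\xi$, we get $\tau_0^2\xi=\alpha\,\tau_0\xi+\beta\,\xi$, where
$$\alpha=\sigma(h)\,\frac{t^q-t}{t-S},\qquad \beta=h\,\sigma(h)\,\frac{f(t)}{t-\theta}\cdot\frac{S-\theta}{f(S)}\cdot\frac{t^q-S}{t-S}.$$

Let $v$ be the normalized valuation of $O_b$. Then $w=v/n$ is integer-valued on $\kappa(t,S)$. We have $w(\alpha)=qw(h)+i$ and $w(\beta)=(q+1)w(h)+j$, with $i,j$ as follows.

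| $t(b)$ | $0$ or $1$ | $\theta$ | $\infty$ |
|---|---|---|---|
| $(i,j)$ | $(1,1)$ | $(1,-1)$ | $(1-q,-q)$ |

In each case $(q+1)i-qj>0$ and $j\equiv\pm1\pmod{q+1}$.

Put $u=\varpi^{-w(\beta)}$, and let $\Lambda_b$ have basis $e_1=u\xi$, $e_2=u^q\tau_0\xi$. This lattice does not depend on $\varpi$, so $G$ permutes the lattices. We have
$$\tau_0e_1=e_2,\qquad \tau_0e_2=u^{n}\beta\,e_1+u^{q^2-q}\alpha\,e_2 .$$
Here $v(u^n\beta)=0$ and $v(u^{q^2-q}\alpha)=(q-1)\big((q+1)i-qj\big)>0$. This proves (a).

Neither $v(u)$ nor $v(u^q)$ is divisible by $n$. So no coordinate of a vector of $\kappa(t,S)^2$ in the basis $e_1,e_2$ has valuation zero. This proves (b).

At $b_0$, the residue of $u^n\beta$ lies in $\kappa^\times\delta_0$. Modulo $\varpi$, the matrix of $\tau_0^2$ is therefore diagonal with entries in $\kappa^\times\delta_0$. This proves (c). ∎

Let $\mathcal V$ be the sheaf on $B\times\mathbb P^1_S$ of vectors of $V$ that lie in $\Lambda_b$ along $\{b\}\times\mathbb P^1_S$ for $b$ over $\Delta$, and have regular entries along every other prime divisor. It is coherent and reflexive on a regular surface, hence a vector bundle. It is $G$-equivariant. Whether a rational map of bundles is regular, or an isomorphism, can be checked in codimension one.

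**Proposition 3.2.**

*(a) Over $B\times\mathbb A^1_S$, the map $\tau_0$ defines a morphism $\sigma^*\mathcal V\to\mathcal V$ whose determinant has divisor $\{\delta_0=0\}$.*

*(b) The map $\delta_0^{-1}\tau_0^2$ defines an isomorphism $\sigma^{2*}\mathcal V\to\mathcal V$ on the complement of $\{S=\theta\}$ in $B\times\mathbb P^1_S$.*

*(c) For $b\in B(\kappa)$, the characteristic polynomial of $\delta_0^{-d/2}\tau_0^d$ on $\mathcal V|_{\{b\}\times\mathbb P^1_S}$ has the form*
$$Z^2-a_bZ+\varepsilon_b,\qquad a_b\in\kappa\Big[\frac1{S-\theta}\Big],\quad \varepsilon_b\in\kappa^\times .$$
*Moreover $a_{b_0}$ is constant and $a_{b_1}$ is not.*

*Proof.* Along the fibres over $\Delta$, assertions (a) and (b) follow from Lemma 3.1(a). Away from those fibres, (a) follows from (1).

The values of $\Phi$ at $S=0$ and $S=1$, and its coefficient of $S^2$, are multiples of square-zero matrices over $\mathbb F_p$. So $\Phi\,\sigma(\Phi)$ is divisible by $f(S)$ and has degree $\le3$ in $S$. Thus $\delta_0^{-1}\Phi\,\sigma(\Phi)$ is regular for $S\neq\theta$ and $t\notin\Delta$, including at $S=\infty$. Its determinant is a unit there, by (1). This proves (b).

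Assertion (b) gives the form of the characteristic polynomial in (c). By Lemma 3.1(c), $a_{b_0}$ is constant.

Put $t_j=t(b_1)^{q^j}$, so that $t_d=t_0$ and $t_{j+1}\ne t_j$. By (1), the matrix $\Phi(t_j,\theta)$ is nilpotent and non-zero, with image and kernel the line $\ell_j$ spanned by $\binom{t_j}1$. It therefore maps $\ell_{j+1}$ onto $\ell_j$. The product $\Phi(t_0,\theta)\cdots\Phi(t_{d-1},\theta)$ thus has rank one and a non-zero eigenvalue. So the trace of $\tau_0^d$ at $b_1$ does not vanish at $S=\theta$, and $a_{b_1}$ has a pole there. ∎

On $\mathbb P^1_t\times\mathbb A^1_S$, consider two sheaves of vectors in $\kappa(t,S)^2$:
$$\mathcal E=\mathcal O(-2\{t=\infty\})^{\oplus2},\qquad \mathcal E'=(\rho_*\mathcal V)^G .$$

**Lemma 3.3.** *We have $\tau_0\mathcal E\subset\mathcal E\subset\mathcal E'$, and $\tau_0^j\mathcal E'\subset\mathcal E$ for large $j$.*

*Proof.* The first inclusion holds because $\deg_t\Phi=q\le2(q-1)$. The two sheaves agree away from $\Delta\times\mathbb A^1_S$. It remains to compare their stalks at a generic point $\eta$ of this divisor.

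Take $b$ over the corresponding point of $\Delta$, and put $\operatorname{ord}x=\max\{i:x\in\varpi^i\Lambda_b\}$. By Lemma 3.1(a), $\operatorname{ord}\tau_0x=q\operatorname{ord}x$. The function $\operatorname{ord}$ is bounded below on the $\tau_0$-stable lattice $\mathcal E_\eta$, so it is non-negative there. Hence $\mathcal E\subset\mathcal E'$.

By Lemma 3.1(b), $\operatorname{ord}\ge q^j$ on $\tau_0^j\mathcal E'_\eta$. Every vector of $\kappa(t,S)^2$ of sufficiently large order lies in $\mathcal E_\eta$. ∎

### The twist

Write $f=f(S)$, and let $\nu$ be a root of
$$P(Z)=Z^5+f^2Z^2+f^3 .$$
Let $A$ be the integral closure of $\mathbb F_p[S,1/f]$ in $\mathbb F_p(S,\nu)$. Put $C=\operatorname{Spec}A$, with smooth completion $\bar C$. The element $\nu$ is a unit of $A$.

**Lemma 3.4.** *The polynomial $P$ is separable and irreducible over $\overline{\mathbb F}_p(S)$, so $C$ is geometrically connected. The ratio of two distinct roots of $P$ is not constant. The function*
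$$\delta=\nu^{-2}\delta_0$$
*on $\bar C_{\mathbb F_q}$ has a pole at every point outside $C_{\mathbb F_q}$.*

*Proof.* At $S=0$ and at $S=1$, the Newton polygon shows that all roots have valuation $3/5$. So $P$ is irreducible. It is separable because $P'=5Z^4+2f^2Z\ne0$.

If $a\nu$ is a root with $a$ constant, then $P(aZ)=a^5P(Z)$. This gives $a^2=a^5=1$, so $a=1$.

Above $S=0$ and $S=1$, the valuation of $\delta$ is $1-6/5<0$. Above $S=\infty$ we have $|\nu|\le|f|^{2/3}=|S|^{4/3}$, since otherwise $\nu^5$ would dominate the other terms of $P(\nu)$. Hence $|\delta|\ge|S|^{1/3}>1$. ∎

Let $\bar M$ be the pullback of $\mathcal V$ to $B\times\bar C$, and let $M$ be its restriction to $B\times C$. We equip $M$ with
$$\tau=\nu^{-1}\tau_0 .$$

We need a $p$-linear version. For odd $p$, put $N=M^{(0)}=M$ and $F=\tau$. For $p=2$, put
$$M^{(i)}=(F_B^i\times\mathrm{id})^*M,\qquad N=M^{(0)}\oplus M^{(1)}.$$
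In that case $F$ is given by the pullback maps $M^{(i)}\to M^{(i+1)}$, followed for $i=1$ by $\tau:M^{(2)}\to M$.

In both cases $N$ is a $G$-equivariant quasi-coherent $\mathcal O_B$-module with a $p$-linear endomorphism $F$, and $F^e=\tau$ on $M$. Its stalks on $B$ are projective, hence free. Proposition 3.2 applies to the Frobenius pullback of $\mathcal V$ underlying $M^{(i)}$, with $\theta^{p^i}$ in place of $\theta$.

Write $\mathcal O\{F\}$ for the twisted polynomial ring with $Fa=a^pF$.

**Proposition 3.5.** *The module $N$ is locally finitely generated over $\mathcal O_B\{F\}$. At every geometric point $\operatorname{Spec}L\to B$, its fibre $N_L$ is free of rank $5$ over $L\{F\}$.*

*Proof.* Let $D$ be the polar divisor of $\delta$. It is defined over $\mathbb F_q$, and its support is the whole boundary of $C$. By Proposition 3.2(a),(b), $\tau^2$ defines a morphism
$$\sigma^{2*}\bar M\to\bar M(D) \tag{2}$$
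that is an isomorphism near $D$.

Let $U\subset B$ be an affine open subset. The finite $\mathcal O(U)$-modules $M_j=\Gamma(U\times\bar C,\bar M(jD))$ exhaust $M(U)$. For large $j$, Serre vanishing identifies $M_j/M_{j-1}$ with the sections of $\bar M(jD)|_D$ over $U$. Then (2) gives
$$M_{j+1}=M_j+\mathcal O(U)\,\tau^2M_j .$$
This proves finite generation for $M$ over $\mathcal O_B\{\tau\}$, and hence for $N$.

For $0\ne x\in M_L$, let $\deg x$ be the least $j\in\mathbb Z$ such that $x$ is a section of $\bar M_L(jD)$. By (2), $\deg\tau^2x=\deg x+1$. So the elements $\tau^{2j}x$ are linearly independent over $L$, and $M_L$ is torsion-free over $L\{\tau\}$.

Since $L$ is perfect, this ring is left and right Euclidean. Hence $M_L$ is free. By Proposition 3.2(a), its rank is
$$\dim_L M_L/\tau M_L=\dim_L\,(L\otimes A)/(S-\theta)=5 .$$
Finally, $N_L=L\{F\}\otimes_{L\{\tau\}}M_L$. ∎

## 4. Frobenius on cohomology

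Call a vector *periodic* if it is fixed by a positive power of $F$. Tensor powers $N^{\otimes m}$ are taken over $\mathcal O_B$, with $F$ acting diagonally.

**Proposition 4.1.**

*(a) $H^1(B,N)^G$ contains an infinite-dimensional $\kappa$-subspace on which $F$ is bijective.*

*(b) $H^0(B,N^{\otimes m})=0$ for all $m\ge1$.*

*(c) $H^1(B,N^{\otimes m})^G$ has no non-zero periodic vector, for all $m\ge1$.*

Throughout the proof, $\varphi=F^{ed}$. This operator is $\kappa$-linear.

### Proof of (a), and of (c) for $m=1$

The group $H=H^1(\mathbb P^1_t,\mathcal E\otimes_{\mathbb F_p[S]}A)$ is $(\kappa\otimes A)^2$, with Čech representatives $t^{-1}x$. On it, $\tau$ acts by $x\mapsto\nu^{-1}\Psi\sigma(x)$, where $\Psi$ is the coefficient of $t^{q-1}$ in $\Phi$. By the choice of $c(t)$, this is the sum of the coefficients of $t$ and $t^2$ in $\Phi_0$:
$$\Psi=\theta(1-S)\begin{pmatrix}0&0\\1&0\end{pmatrix}+(\theta-1)S\begin{pmatrix}1&-1\\1&-1\end{pmatrix},\qquad \Psi^2=\theta(\theta-1)f .$$
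Thus $\varphi=\tau^d$ acts on $H$ as multiplication by
$$\big(\theta(\theta-1)f\nu^{-2}\big)^{d/2}.$$
This is a unit of the domain $\kappa\otimes A$. It is not constant, since $\nu$ has degree $5$ over $\overline{\mathbb F}_p(S)$. So $\tau$ is bijective on $H$ and has no non-zero periodic vector there.

Since $|G|$ is prime to $p$, we have $H^1(B,M)^G=H^1(\mathbb P^1_t,\mathcal E'\otimes_{\mathbb F_p[S]}A)$. Lemma 3.3 gives $\tau$-equivariant additive maps
$$H\to H^1(B,M)^G,\qquad H^1(B,M)^G\to H,$$
whose composites in both orders equal $\tau^j$. The first map is $\kappa$-linear, and it is injective because $\tau$ is injective on $H$. The second is injective on periodic vectors, so $H^1(B,M)^G$ has none except $0$.

This proves both claims for odd $p$. For $p=2$, use $H\oplus FH$ in (a). For (c), the components of a periodic vector are periodic, and $F$ maps the periodic vectors of $H^1(B,M^{(1)})^G$ injectively to those of $H^1(B,M)^G$. ∎

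### Eigenvalues on sections

The ring $R=\kappa\otimes A^{\otimes m}$ is a regular domain of dimension $m$. The sheaf $N^{\otimes m}$ is a direct sum of external products
$$\mathcal M=M^{(i_1)}\boxtimes\dots\boxtimes M^{(i_m)}.$$
These are vector bundles of rank $2^m$ on $B\times C^m=B_R$. Each is stable under $G$ and under $\varphi$, which is $R$-linear. We may treat them separately. Fix one, and put $\theta_j=\theta^{p^{i_j}}$.

Let $R\to\Omega$ be a homomorphism to an algebraically closed field. Let $s_j,\nu_j\in\Omega$ be the images of $S,\nu$ from the $j$-th factor, and put
$$\delta_j=\nu_j^{-2}f(s_j)(s_j-\theta_j)\qquad(1\le j\le m).$$

**Lemma 4.2.** *Suppose $\varphi$ has an eigenvalue $\lambda\ne0$ on $H^0(B_\Omega,\mathcal M_\Omega)$. Then:*

*(i) $\lambda$ is a root of unity times $(\delta_1\cdots\delta_m)^{d/2}$;*

*(ii) there is no valuation $v$ of $\Omega$ such that $v(s_j-\theta_j)>0$ for exactly one index $j$.*

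*Proof.* At a point $b\in B(\kappa)$, the operator $\varphi$ multiplies orders of vanishing by at least $q^d$. So an eigenvector for $\lambda$ does not vanish at $b$, and $\lambda$ is an eigenvalue on the fibre at $b$. It is therefore a product of eigenvalues on the $m$ tensor factors.

At $b_0$ this gives (i), by Proposition 3.2(c). In particular $s_j\ne\theta_j$ for all $j$.

At $b_1$ it gives $\lambda=\prod_j\delta_j^{d/2}\gamma_j$, where $\gamma_j^2-a_j\gamma_j+\varepsilon_j=0$. Here $\varepsilon_j\in\kappa^\times$, and $a_j$ is the value at $1/(s_j-\theta_j)$ of a non-constant polynomial over $\kappa$. For every valuation $v$ it follows that
$$v(\gamma_j)\ne0\iff v(a_j)<0\iff v(s_j-\theta_j)>0 .$$
By (i), $\prod_j\gamma_j$ is a root of unity. This proves (ii). ∎

### Proof of (b)

Let $\Omega$ be an algebraic closure of $\operatorname{Frac}R$. Then $H^0(B_R,\mathcal M)$ embeds in the finite-dimensional space $H^0(B_\Omega,\mathcal M_\Omega)$, on which $\varphi$ is injective by Proposition 3.2(a). If this space is non-zero, Lemma 4.2 applies. But the $s_j$ are algebraically independent, so an extension of the $(s_1-\theta_1)$-adic valuation of $\kappa(s_1,\dots,s_m)$ contradicts (ii). ∎

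### Proof of (c) for $m\ge2$

Put $\mathcal H=H^1(B_R,\mathcal M)$. The cohomology of $\mathcal M$ is computed by a complex of finite projective $R$-modules in degrees $0$ and $1$ [Mu, §5]. By (b), $\mathcal H$ has projective dimension $\le1$. By the Auslander–Buchsbaum formula, its associated primes have height $\le1$.

Suppose that the $R$-module $\ker(\varphi^l-1\mid\mathcal H^G)$ is non-zero for some $l\ge1$. Let $\mathfrak p$ be one of its associated primes.

*Case 1: $\mathfrak p$ has height one.* Let $\varpi$ be a uniformizer of $R_\mathfrak p$. Then $\mathcal H_\mathfrak p$ contains a non-zero periodic vector killed by $\varpi$. The long exact sequence for multiplication by $\varpi$, together with (b), gives a $\varphi$-equivariant isomorphism
$$\mathcal H_\mathfrak p[\varpi]\simeq H^0(B_{\kappa(\mathfrak p)},\mathcal M_{\kappa(\mathfrak p)}).$$
So Lemma 4.2 applies with $\Omega=\overline{\kappa(\mathfrak p)}$ and $\lambda$ a root of unity. By (i), $\delta_1\cdots\delta_m$ is a root of unity.

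After renumbering, $s_1,\dots,s_{m-1}$ are algebraically independent. Let $v$ extend the $(s_1-\theta_1)$-adic valuation of $\kappa(s_1,\dots,s_{m-1})$. For $1<j<m$ it is trivial on $\kappa(s_j,\nu_j)$, so $v(s_j-\theta_j)=v(\delta_j)=0$. By (ii), $v(s_m-\theta_m)>0$.

For $j=1$ and $j=m$, the element $f(s_j)$ is then a $v$-unit, and so is $\nu_j$. Hence $v(\delta_1)>0$ and $v(\delta_m)>0$. This gives $v(\delta_1\cdots\delta_m)>0$, a contradiction.

*Case 2: $\mathfrak p=0$.* Put $L=\kappa(s_1,\dots,s_m)\subset\operatorname{Frac}R$ and $r=2^m$. Over $\operatorname{Frac}R$, the bundle $\mathcal M$ comes from the corresponding external product $\mathcal W$ on $B_L$ of copies of $\mathcal V$ and its Frobenius pullback. We have
$$\varphi=(\nu_1\cdots\nu_m)^{-d}\varphi_0,$$
where $\varphi_0$ is induced by $\tau_0^d$ and is defined over $L$. Hence, for some root of unity $\zeta$, the element $\zeta(\nu_1\cdots\nu_m)^d$ is an eigenvalue of $\varphi_0$ on the $L$-vector space $H^1(B_L,\mathcal W)^G$.

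We bound the dimension of this space. The bundle $\mathcal W$ has degree $0$, since it is isomorphic to its pullback under a map of degree $q^d$. Put $\mathcal W'=(\rho_*\mathcal W)^G$.

The inclusion $\rho^*\mathcal W'\subset\mathcal W$ is an equality away from the $4|G|/n$ ramification points. At each of them, the completed stalk of $\mathcal W$ has a basis of eigenvectors for the inertia group. Each basis vector becomes invariant after multiplication by a power, of exponent at most $n-1$, of a suitable uniformizer. So the cokernel has length at most $r(n-1)$ at each such point, and $\deg\mathcal W'>-4r$. By (b) and Riemann–Roch on $\mathbb P^1$,
$$\dim_LH^1(B_L,\mathcal W)^G=-\deg\mathcal W'-r<3\cdot2^m. \tag{3}$$

On the other hand, $C^m$ is geometrically connected. So the conjugates of $(\nu_1,\dots,\nu_m)$ over $\overline{\mathbb F}_p(s_1,\dots,s_m)$ are all $5^m$ tuples of roots. Suppose two such tuples satisfy $\prod_j(\nu_j'/\nu_j'')^d=1$. Then each ratio $\nu'_j/\nu''_j$ is algebraic both over $\kappa(s_j)$ and over $\kappa(s_i:i\ne j)$. It is therefore constant, and equals $1$ by Lemma 3.4.

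The eigenvalue $\zeta(\nu_1\cdots\nu_m)^d$ thus has degree at least $5^m$ over $L$. Since $5^m>3\cdot2^m$ for $m\ge2$, this contradicts (3). ∎

## 5. The varieties

Define the $\mathcal O_B$-algebra
$$\mathcal A=\operatorname{Sym}_{\mathcal O_B}(N)\big/(x^p-Fx:\ x\in N),$$
and put $X=(\operatorname{Spec}_B\mathcal A)\otimes_\kappa k$. The group $G$ acts on $X$, compatibly with its action on $B$. The $p$-th power map of $\mathcal A$ extends the map $F$ on $N$.

**Proposition 5.1.** *The scheme $X$ is a smooth quasi-projective variety of dimension $6$. It is smooth over $B_k$, with geometric fibres $\mathbb A^5$. Moreover:*

*(a) $\mathcal O(X)=k$;*

*(b) $H^1(X,\mathcal O_X)^G$ contains an infinite-dimensional subspace on which $F$ is bijective;*

*(c) $H^1_{\text{ét}}(X,\mathbb Z/p)^G=0$.*

*Proof.* Let $\mathcal A_m\subset\mathcal A$ be spanned by the products of at most $m$ sections of $N$. This filtration is stable under $F$ and $G$.

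Let $(x_i)$ be a basis of a stalk of $N$. The relations $x_i^p-Fx_i$ generate the defining ideal, and their leading monomials $x_i^p$ are pairwise coprime. So the monomials with all exponents $<p$ form a basis of the stalk of $\mathcal A$. (This is the Poincaré–Birkhoff–Witt theorem for an abelian restricted Lie algebra.) Hence $\mathcal A$ is flat, $\mathcal A_1=\mathcal O_B\oplus N$, and
$$T^m:=\mathcal A_m/\mathcal A_{m-1}$$
is the degree $m$ part of $\operatorname{Sym}(N)/(x^p:x\in N)$.

By Proposition 3.5, $X\to B_k$ is of finite type with geometric fibres $\mathbb A^5$. Being flat, it is smooth, and $X$ is connected. Being affine over $B_k$, the variety $X$ is quasi-projective.

For $m\ge1$, symmetrization
$$y_1\cdots y_m\longmapsto\sum_{s\in\mathfrak S_m}y_{s(1)}\otimes\dots\otimes y_{s(m)}$$
kills the monomials having an exponent $\ge p$. It sends every other monomial to a unit times the sum of the corresponding $\mathfrak S_m$-orbit of basis tensors. It therefore gives an $F$- and $G$-equivariant exact sequence
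$$0\to T^m\to N^{\otimes m}\to Q^m\to0,$$
in which $Q^m$ has free stalks.

By Proposition 4.1(b), $H^0(B,T^m)=0$. This proves (a), and gives exact sequences
$$0\to H^1(B,\mathcal A_{m-1})\to H^1(B,\mathcal A_m)\to H^1(B,T^m)\to0. \tag{4}$$
Thus $H^1(B,\mathcal A)$ is the increasing union of the groups $H^1(B,\mathcal A_m)$. In particular it contains $H^1(B,N)$. Since $H^1(X,\mathcal O_X)=H^1(B,\mathcal A)\otimes_\kappa k$ and $k$ is perfect, Proposition 4.1(a) gives (b).

For (c), we first show that $H^0(B,Q^m)$ has no non-zero periodic vector. It embeds in the geometric generic fibre $Q^m_L$. Grade $N_L\simeq L\{F\}^5$ by the power of $F$. Symmetrization respects the induced gradings, so $Q^m_L$ is graded, and $F$ raises degrees by $m$. Comparing lowest-degree terms excludes periodic vectors.

The exact sequence
$$0\to H^0(B,Q^m)^G\to H^1(B,T^m)^G\to H^1(B,N^{\otimes m})^G$$
and Proposition 4.1(c) now show that $H^1(B,T^m)^G$ has no non-zero periodic vector. Also $H^1(B,\mathcal A_0)^G=H^1(\mathbb P^1,\mathcal O)=0$. By (4), the space $U=H^1(B,\mathcal A)^G$ has no non-zero periodic vector.

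Let $y\in U\otimes_\kappa k$ be fixed by $F$. Let $U_0\subset U$ be the smallest $\kappa$-subspace with $y\in U_0\otimes k$. It is finite-dimensional. Since $y=F^{ed}y$ lies in $\varphi(U_0)\otimes k$, we have $U_0\subset\varphi(U_0)$. So $\varphi$ permutes the finite set $U_0$. Hence $U_0=0$ and $y=0$.

By (a) and the Artin–Schreier sequence, $H^1_{\text{ét}}(X,\mathbb Z/p)=H^1(X,\mathcal O_X)^{F=1}$. This proves (c). ∎

The quotient $X/G$ is a normal quasi-projective variety. Let $W$ be its smooth locus.

**Proposition 5.2.** *We have $\mathcal O(W)=k$, and $H^1(W,\mathcal O_W)$ contains an infinite-dimensional subspace on which $F$ is bijective. The group $\pi_1(W)^{\rm ab}$ is finite, of order prime to $p$.*

*Proof.* Let $X'\subset X$ be the preimage of $W$. Its complement has codimension $\ge2$. So $\mathcal O(X')=k$, and $H^1(X,\mathcal O)$ injects into $H^1(X',\mathcal O)$. Since $|G|$ is prime to $p$, we have $H^i(W,\mathcal O)=H^i(X',\mathcal O)^G$. This gives the first two assertions.

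A connected $\mathbb Z/p$-covering of $W$ would stay connected on $X'$, because $|G|$ is prime to $p$. By purity of the branch locus it would define a non-zero class in $H^1_{\text{ét}}(X,\mathbb Z/p)^G$. Proposition 5.1(c) excludes this. So the pro-$p$ part of $\pi_1(W)^{\rm ab}$ is trivial.

Now let $W_1\to W$ be a connected cyclic étale covering of degree prime to $p$. The morphism $W\to B_k/G=\mathbb P^1$ has geometric generic fibre $\mathbb A^5$, which by Kummer theory has no non-trivial coverings of this kind. So $k(W_1)=k(W)L$ for a cyclic extension $L/k(t)$ of the same degree.

The extension $k(X)L/k(X)$ is unramified over $X'$, and $X'\to B_k$ is smooth and surjective. Hence $k(B_k)L/k(B_k)$ is everywhere unramified. So $L/k(t)$ is unramified outside $\Delta$, with ramification indices dividing $n$. Its Galois group is generated by inertia, hence killed by $n$. By Kummer theory, $L\subset k(B_k)$. There are therefore only finitely many coverings $W_1$. ∎

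*Proof of Theorem A.* By Proposition 5.2 and Corollary 2.1, the smooth quasi-projective variety $W^{[2]}$, of dimension $12$, has finite fundamental group of order prime to $p$. Let $Y\to W^{[2]}$ be its universal covering.

Then $Y$ is smooth and quasi-projective of dimension $12$, and $\pi_1(Y)=1$. By the remark at the start of §2, $\mathcal O(Y)=k$. The degree of the covering is prime to $p$, so the trace shows that pullback is injective on $H^1(\mathcal O)$. With Corollary 2.1 we obtain $F$-equivariant injections
$$H^1(W,\mathcal O)\hookrightarrow H^1(W^{[2]},\mathcal O)\hookrightarrow H^1(Y,\mathcal O).$$
Proposition 5.2 now provides the required subspace. ∎
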